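\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Morse}{\operatorname{Morse}}
\newcommand{\stab}{\operatorname{stabMorse}}
\newcommand{\Crit}{\operatorname{Crit}}

\begin{document}

\title[The exact minimum of Hamiltonian fixed points]{The exact minimum of the number of Hamiltonian fixed points on symplectically aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on a closed symplectically aspherical manifold of dimension at least eight, the least number of fixed points of a nondegenerate Hamiltonian diffeomorphism is equal to the stable Morse number. The same holds for Lagrangian intersections. As a consequence, the Morse number form of Arnold's conjecture fails on symplectically aspherical manifolds and in cotangent bundles.
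\end{abstract}


\maketitle

\section{Introduction}
Arnold's conjectures compare the fixed points of a Hamiltonian diffeomorphism, and the intersections of a Lagrangian submanifold with its Hamiltonian images, with the critical points of a function. Let $\Morse(M)$ be the least number of critical points of a Morse function on a closed manifold $M$. The strong nondegenerate form reads as follows.

\begin{conj}[cf.~Appendix 9 in \cite{Arn}]
\label{conj}
A nondegenerate Hamiltonian diffeomorphism of a closed symplectic manifold $X$ has at least $\Morse(X)$ fixed points. A Hamiltonian image of the zero section $L\subset T^*L$ which is transverse to $L$ meets it in at least $\Morse(L)$ points.
\end{conj}

Allowing auxiliary quadratic variables leads to the \emph{stable Morse number} $\stab(M)\le\Morse(M)$; see Section~\ref{sec:morse}. Dimitroglou Rizell--Golovko \cite{DRG} proved that $\stab(L)$ bounds the number of transverse intersections from below when $L\subset X$ is relatively spin and both the area and the Maslov class vanish on $\pi_2(X,L)$. They deduced the bound $\stab(X)$ for fixed points on symplectically aspherical manifolds. The first half of Conjecture~\ref{conj} has recently been disproved \cite{OAI1,OAI2}, but the counterexamples contain spheres of positive area. In the aspherical setting it remained to decide whether the true minimum is the Morse number, the stable Morse number, or something in between.

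We settle this in all dimensions from eight on, by turning the inequalities of \cite{DRG} into exact formulas.

\begin{thm}
\label{thm:lag}
Let $L\subset(X,\omega)$ be a closed connected Lagrangian submanifold with $\dim L\ge 8$. Every neighbourhood of $L$ supports a Hamiltonian isotopy $\phi^t$ for which $\phi^1(L)$ meets $L$ transversely in exactly $\stab(L)$ points.

Suppose in addition that $X$ has bounded geometry, that $L$ is relatively spin, and that the area and the Maslov class vanish on $\pi_2(X,L)$; or else that $L$ is the zero section of $X=T^*L$. Then
\[
\min\{\#(L\cap\phi(L))\ :\ \phi\text{ Hamiltonian},\ \phi(L)\pitchfork L\}=\stab(L).
\]
\end{thm}

The statement for fixed points does not follow by applying this to the diagonal, since the Lagrangian obtained need not be a graph. It has a parallel proof.

\begin{thm}
\label{thm:ham}
Let $(X,\omega)$ be a closed connected symplectic manifold with $\dim X\ge 8$. There are Hamiltonian isotopies $\phi^t$, $t\in[0,1]$, arbitrarily $C^0$-close to the identity, for which $\phi^1$ has exactly $\stab(X)$ fixed points, all nondegenerate and with contractible orbits.

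If $X$ is symplectically aspherical, then
\[
\min\{\#\operatorname{Fix}(\phi)\ :\ \phi\text{ Hamiltonian and nondegenerate}\}=\stab(X).
\]
\end{thm}

\begin{remark}
\label{rem}
The existence statements need no hypothesis on $\omega$, on the Maslov class or on spin structures. On an arbitrary $X$ as in Theorem~\ref{thm:ham}, the number $\stab(X)$ is still the exact minimum among $C^0$-small isotopies (Section~\ref{sec:hamproof}), although large isotopies may have fewer fixed points \cite{OAI2}. In dimensions at most two the two Morse numbers agree. Our method leaves dimensions three to seven open.
\end{remark}

In particular, \emph{every} closed symplectic manifold of dimension at least eight whose two Morse numbers differ violates Conjecture~\ref{conj}. Write $d(\Gamma)$ for the least number of generators of a group $\Gamma$.

\begin{cor}
\label{cor}
Let $n\ge 8$ and $D>0$.
\begin{enumerate}
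\item If $n$ is even, there is a symplectically aspherical closed K\"ahler manifold $X$ of real dimension $n$ with a nondegenerate Hamiltonian diffeomorphism having fewer than $\Morse(X)-D$ fixed points.
\item There is a closed spin $n$-manifold $L$ with $\Morse(L)\ge d(\pi_1L)>D$ such that some Hamiltonian image of the zero section of $T^*L$ meets it transversely in at most ten points.
\end{enumerate}
\end{cor}

The lower bounds in the two theorems are those of \cite{DRG} and \cite{LS}. Our contribution is the matching construction. The gap between the two Morse numbers is caused by handles of index at most three and by their duals. We compress these handles into a submanifold $N$ of codimension two, near which a Morse function has the form $g(x)+|y|^2$ with $y\in\R^2$. A rotation of the normal planes by a small positive angle can be deformed to a rotation by a small negative angle without passing through the identity. Close to $N$, this replaces $g+|y|^2$ by $g-|y|^2$ and creates no fixed points. All indices there go up by two, into the range where the Whitney trick is available, and the superfluous critical points can be cancelled.

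The closest earlier construction is OpenAI's counterexample \cite{OAI1} on $Y^4\times(S^2)^4$. There a stable Morse function on $Y\times\R^8$ is simplified by handle moves and inserted near the poles of the spheres, where it is matched with a global rotation. We owe to that paper the idea of combining handle moves in a fixed number of extra variables with a rotation. The new points here are that the extra variables are found inside an arbitrary manifold, that the rotation is local, and that the resulting count is the optimal one.

\section{Background and previous results}
\subsection{Stable Morse numbers and based complexes}
\label{sec:morse}
Let $M$ be closed and connected. The number $\stab(M)$ is the least number of critical points of a Morse function $F\colon M\times\R^k\to\R$, for any $k\ge0$, such that $dF-dQ$ is bounded for some nondegenerate quadratic form $Q$ on $\R^k$.

Put $\Gamma=\pi_1(M)$ and $\Lambda=\Z[\Gamma]$. A \emph{based complex} is a chain complex of free $\Lambda$-modules with a finite graded basis, and its \emph{rank} is the size of that basis. A handle decomposition of $M$ gives a based complex, the \emph{handle complex}, whose simple homotopy type depends only on $M$.

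\begin{thm}[{\cite[Theorem 2.2 and Corollary 2.6]{Dam}; see also \cite{EG}}]
\label{thm:damian}
The least rank of a based complex simple homotopy equivalent to a handle complex of $M$ is $\stab(M)$.
\end{thm}

For a based free module $P$, let $E_k(P)$ be the complex $\id\colon P\to P$ in degrees $k+1$ and $k$. A change of basis is \emph{elementary} if it is a composition of permutations, multiplications of a basis element by an element of $\pm\Gamma$, and additions of a multiple of one basis element to another. We shall use the algebraic form of handle trading several times.

\begin{lem}
\label{lem:trade}
Let $C$ be a based complex and let $P\subset\partial C_{k+1}$ be spanned by some of the basis elements of $C_k$. Then $C$ is simple homotopy equivalent to a based complex of the same rank, obtained by removing $P$ from degree $k$ and adding it in degree $k+2$. The new differential is split injective on $P$.
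\end{lem}
\begin{proof}
Choose $\sigma\colon P\to C_{k+1}$ with $\partial\sigma=\id_P$. Together with the inclusion of $P$, it defines a chain map $E_k(P)\to C$, whose cone is simple homotopy equivalent to $C$. The copy of $P$ in degree $k+1$ of the cone and $P\subset C_k$ span a subcomplex $E_k(P)$. The quotient is the required complex. Its differential on $P$ is $\sigma$.
\end{proof}

\subsection{Notions from symplectic geometry}
A fixed point of $\phi$ is \emph{nondegenerate} if $1$ is not an eigenvalue of $d\phi$ there. We call $(X,\omega)$ \emph{symplectically aspherical} if $[\omega]$ and $c_1$ both vanish on $\pi_2(X)$. If $F$ is a Morse function on a compact symplectic manifold, with Hamiltonian flow $\phi^t_F$ tangent to the boundary if there is one, then for small $\eps>0$ the fixed points of $\phi^\eps_F$ are the critical points of $F$, and they are nondegenerate. We write $D_r$ for the closed disc of radius $r$ in $\R^2$.

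We need one $h$-principle, which is Gromov's theorem on directed embeddings in the case of symplectic planes.

\begin{thm}[{\cite[Theorem 2.2.1]{EM}}]
\label{thm:gromov}
Let $V$ be an open manifold embedded with positive codimension in a symplectic manifold $W$. If $TV$ is homotopic, through subbundles of $TW|_V$, to a symplectic subbundle, then the embedding is isotopic to one with symplectic image.
\end{thm}

\subsection{Previous results}
Floer's theory \cite{Flo} and its extensions bound the number of nondegenerate fixed points on any closed symplectic manifold in terms of homology, with finite field coefficients by Abouzaid--Blumberg \cite{AB} and with integer coefficients by Bai--Xu \cite{BX}. Ono--Pajitnov \cite{OP} and Barraud \cite{Bar} obtained bounds involving the fundamental group.

The stable Morse bound in cotangent bundles is due to Laudenbach--Sikorav \cite{LS}. Under the other hypotheses of Theorems~\ref{thm:lag} and~\ref{thm:ham} it is the main result of \cite{DRG}, where an independent proof by P\"oder is also recorded. That paper treats generic $\phi$, which suffices because a transverse count is unchanged by small perturbations. Fredrich \cite{Fre} has given a generating function proof for certain exact Lagrangians. For possibly degenerate fixed points, Arnold's conjecture holds on symplectically aspherical manifolds by Rudyak--Oprea \cite{RO} and fails on $S^2\times S^2$ by Jiao \cite{Jiao}.

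Damian \cite{Dam} found manifolds with $\stab<\Morse$. The examples of \cite{OAI1} violate Conjecture~\ref{conj} in dimension twelve, and those of \cite{OAI2} are simply connected manifolds of dimension twenty-two which violate even the stable Morse bound. We know of no earlier violation on a symplectically aspherical manifold or in a cotangent bundle.

\section{Examples where the two Morse numbers differ}
\label{sec:examples}
As in \cite{Dam,OAI1}, the examples come from powers of a finite perfect group. These need many generators, while their augmentation ideals need few \cite{CGK}.

\subsubsection*{The groups}
Let $B=SL(2,\F_5)$ and $A_m=B^m$ with $m\ge2$. (The letter $A_m$ never denotes an alternating group here.) Then $d(A_m)\ge\log_{120}m$: if $m>120^d$, any $d$ elements of $A_m$ lie in a proper subgroup on which two coordinates agree.

\begin{lem}
\label{lem:swan}
For $\Lambda=\Z[A_m]$ there is an exact sequence $\Lambda^2\to\Lambda^2\to\Lambda\to\Z\to0$.
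\end{lem}
\begin{proof}
Write $h^j(V)=\dim H^j(A_m;V)$. The group $A_m$ contains $(\Z/2)^2$, so its cohomology is not periodic. For such a finite group, Swan \cite[Theorem 5.1]{Swan} shows that $\Z$ has a free resolution with ranks $f_0,f_1,\dots$ provided that
\[
(f_j-f_{j-1}+\cdots)\dim V\ge h^j(V)-h^{j-1}(V)+\cdots
\]
for all $j$, all primes $p$ dividing the order of the group, and all simple modules $V$ over $\F_p$. We may choose $f_3,f_4,\dots$ successively as large as needed. So it suffices to show that $h^0$, $h^1-h^0$ and $h^2-h^1+h^0$ are at most $\dim V$.

By additivity we may work over $\overline{\F}_p$, where a simple module is a tensor product $V_1\otimes\dots\otimes V_m$ of simple $B$-modules. The group $B$ is perfect and has a presentation with two generators and two relations. Hence the three inequalities hold for $B$, and $H^1(B)=H^2(B)=0$ with trivial coefficients. By the K\"unneth formula, trivial factors $V_i$ can be discarded in degrees at most two. This settles the case of at most one nontrivial factor. With two nontrivial factors $V_1,V_2$ we have $h^0=h^1=0$ and $h^2=\dim H^1(B;V_1)\cdot\dim H^1(B;V_2)\le\dim V$. With more, $h^0=h^1=h^2=0$.
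\end{proof}

\begin{prop}
\label{prp:gap}
If $M$ is closed and connected with $\pi_1(M)=\Gamma=\Z^k\times A_m$, then
\[
\Morse(M)-\stab(M)\ge 2(\log_{120}m-2k-4).
\]
\end{prop}
\begin{proof}
Let $G$ be the handle complex of a Morse function with $\Morse(M)$ critical points. It has one $0$-handle, and $c\ge\log_{120}m$ handles of index one. We may assume $c>k+2$. The image of $\partial\colon G_1\to G_0$ is the augmentation ideal, which by Lemma~\ref{lem:swan} has $k+2$ generators.

Add $E_1(\Lambda^{k+2})$ to $G$. Add elements of $G_1$ to the new basis elements of degree one, so that their boundaries become these generators. Then subtract combinations of the new elements from the $c$ old ones, so that the latter become cycles. They are boundaries, as $H_1(G)=0$. Lemma~\ref{lem:trade} moves their span $P$ to degree three, where $\partial|_P$ is split injective.

The ring $\Lambda$ is finite over a commutative Noetherian ring of dimension $k+1$. By Bass \cite[Theorems 4.2(a) and 11.1]{Bass}, elementary matrices act transitively on the unimodular vectors of $\Lambda^j$ for $j\ge k+3$. While $P$ has rank at least $k+3$, so does the module in degree two. We can then make the boundary of a basis element of $P$ into a basis element and divide by the resulting subcomplex $E_2(\Lambda)$. The differential stays split injective on the rest of $P$. After $c-k-2$ steps the rank is $\Morse(M)+2(k+2)-2(c-k-2)$. Now apply Theorem~\ref{thm:damian}.
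\end{proof}

\subsubsection*{Symplectically aspherical projective manifolds}
\begin{prop}
\label{prp:kahler}
For $j\ge2$ there is a symplectically aspherical projective manifold $X$ of complex dimension $j$ with $\pi_1(X)=\Z^{2j+2}\times A_m$.
\end{prop}
\begin{proof}
By Serre \cite{Serre} there is a smooth projective surface $Y$ with $\pi_1(Y)=A_m$. Let $T$ be an abelian variety of dimension $j+1$, and let $\mathcal L_Y,\mathcal L_T$ be very ample line bundles. Fix $e>j+1$, and let $Z\subset Y\times T$ be cut out by two general sections of $\mathcal L_Y^{e}\boxtimes\mathcal L_T$. By the theorems of Bertini and Lefschetz, $Z$ is smooth of dimension $j+1$ and $\pi_1(Z)=\pi_1(Y\times T)$.

Vanishing on a given positive-dimensional subvariety of a fibre $Y\times\{t\}$ imposes at least $e+1>\dim T$ conditions on a section. So the first section vanishes on no fibre, and the second vanishes on no component of the curves which the first cuts out in the fibres. Thus $Z\to T$ is finite. The pull-back $\mathcal H$ of $\mathcal L_T$ to $Z$ is therefore ample, and $c_1(\mathcal H)$ vanishes on $\pi_2(Z)$ because $\pi_2(T)=0$.

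For large $l$, let $X$ be a smooth divisor of the very ample bundle $\mathcal H^l\otimes K_Z^{-1}$. Then $\pi_1(X)=\pi_1(Z)$ and $K_X=\mathcal H^l|_X$. A K\"ahler form in the class $c_1(\mathcal H)$ makes $X$ symplectically aspherical.
\end{proof}

\subsubsection*{Manifolds with bounded stable Morse number}
\begin{prop}
\label{prp:ten}
For $n\ge8$ there is a closed spin $n$-manifold $L$ with $\pi_1(L)=A_m$ and $\stab(L)\le10$.
\end{prop}
\begin{proof}
Let $C$ be the complex $\Lambda^2\to\Lambda^2\to\Lambda$ of Lemma~\ref{lem:swan}. We realise it by a $3$-complex following Wall \cite{Wall1}. Let $Y$ be a finite presentation complex of $A_m$, and choose a chain map $C_*(\widetilde Y)\to C$ covering $\id_\Z$. Wedging $Y$ with $2$-spheres, we make this map onto on $H_2$. Its cone then has homology only in the top degree three. This homology is the kernel of $\pi_2(Y)\to H_2(C)$, and it is stably free. After wedging on more spheres, it is free and has a basis for which the torsion vanishes. Attaching $3$-cells along that basis gives a finite complex $K$ with $C_*(\widetilde K)$ simple homotopy equivalent to $C$.

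Embed a simplicial model of $K$ in $\R^n$, let $W$ be a smooth regular neighbourhood, and let $L$ be the double of $W$. Then $\pi_1(L)=\pi_1(\partial W)=A_m$, and $L=\partial(W\times[0,1])$ is stably parallelisable. The chain complex of $L$ over $\Lambda$ is an extension of that of $(W,\partial W)$ by that of $W$. These are simple homotopy equivalent to the $n$-dual of $C$ and to $C$ respectively, each of rank five. Theorem~\ref{thm:damian} gives the bound.
\end{proof}

\section{Stabilisation inside the manifold and proofs of Theorems~\ref{thm:lag} and~\ref{thm:ham}}
In this section $M$ is a closed connected manifold of dimension $n\ge8$, and $\Lambda=\Z[\pi_1(M)]$. Handles are always attached in order of index.

\subsection{Comparing a handle complex with a minimal complex}
The next lemma is a version of a classical stabilisation argument. What matters to us is the range of degrees.

\begin{lem}
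\label{lem:alg}
Let $G$ be a handle complex of $M$ with one $0$-handle and one $n$-handle. There are a based complex $C$ of rank $\stab(M)$ and finite sums $T,T'$ of complexes $E_k(\Lambda)$, $1\le k\le n-2$, such that elementary changes of basis in degrees $1,\dots,n-1$ turn $G\oplus T$ into $C\oplus T'$.
\end{lem}
\begin{proof}
Take $C$ of rank $\stab(M)$ as in Theorem~\ref{thm:damian}. If its lowest degree $k$ is negative, then $C_k=\partial C_{k+1}$, and Lemma~\ref{lem:trade} removes that degree. So we may assume that $C$ starts in degree zero. After an integral change of basis, the basis elements of $C_0$ map to $1,0,\dots,0$ in $H_0(C)=\Z$. Trading all but the first gives $C_0=\Lambda$. By Poincar\'e duality, the cohomology of $\operatorname{Hom}_\Lambda(C,\Lambda)$ vanishes above degree $n$ and is infinite cyclic in degree $n$. The dual argument therefore makes $C$ end with $C_n=\Lambda$, without affecting $C_0$. The rank has not changed.

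Let $\Phi\colon G\to C$ be a simple homotopy equivalence. Up to sign, the image of the basis element of $G_0$ is homologous to the basis element of $C_0$. After a sign change and a chain homotopy, $\Phi_0$ is the identity. Dually, we arrange that $\Phi_n$ is the identity.

Suppose that $\Phi$ is an isomorphism in degrees less than $k$. As $\Phi$ is a quasi-isomorphism, the map $(\Phi,\partial)\colon G_k\oplus C_{k+1}\to C_k$ is onto. Choose $u\colon C_k\to G_k$ and $\sigma\colon C_k\to C_{k+1}$ with $\Phi u+\partial\sigma=\id$. Define
\[
\Phi'\colon G\oplus E_k(C_k)\to C\oplus E_k(G_k)
\]
to be $\Phi$ in degrees other than $k$ and $k+1$, and put
\begin{align*}
\Phi'_k(a,b)&=(\Phi(a-ub)+b,\ a-ub),\\
\Phi'_{k+1}(a,b)&=(\Phi a+\sigma b,\ \partial a-ub).
\end{align*}
The identity $\Phi u+\partial\sigma=\id$ shows that $\Phi'$ is a chain map. It is a simple homotopy equivalence, since its component $G\to C$ is $\Phi$. The map $\Phi'_k$ is a composition of two block triangular maps and a permutation, so it is an elementary isomorphism.

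Apply this step for $k=1,2,3$, each time to the enlarged complexes. Then apply its dual for $k=n-1,\dots,5$; the dual step adds complexes $E_{k-1}$ and affects only degrees $k$ and $k-1$. We obtain a simple homotopy equivalence which is an elementary isomorphism in each degree except possibly four. Its cone is acyclic, so it is an isomorphism in degree four as well, and this isomorphism vanishes in the Whitehead group. It becomes elementary after adding enough copies of $E_3(\Lambda)$ to both sides.
\end{proof}

\subsection{Moving the low handles into codimension two}
We use the following facts from the proof of the $s$-cobordism theorem \cite{Ker,Mil}. First, the birth of a pair of handles adds a summand $E_k(\Lambda)$ to the handle complex of $M$, for any $1\le k\le n-2$. Next, let $S$ be a compact $n$-dimensional cobordism, possibly with a product side boundary. Suppose that its lower end is connected and that its handles have indices in $[3,n-3]$. Then all regular levels have fundamental group $\pi_1(S)$, and:
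\begin{itemize}
\item[(H1)] elementary changes of basis are realised by handle slides and by changes of lifts and orientations;
\item[(H2)] the two handles of a based direct summand $E_k(\Lambda)$ can be cancelled by the Whitney trick, leaving the complementary summand.
\end{itemize}
These operations change a Morse function only on a compact subset of the interior of $S$.

The following is a handle-by-handle form of the desuspension of thickenings \cite{Wall2}.

\begin{lem}
\label{lem:compress}
Let $W$ be a compact $n$-manifold built from one $0$-handle and handles of index at most three. After isotopies of the attaching maps and rounding of corners, $W=N\times D_1$, and the handles of $W$ are the products of $D_1$ with the handles of an $(n-2)$-manifold $N$. The handle complex is unchanged.
\end{lem}
\begin{proof}
Let $1\le k\le3$, and suppose that the handles of index less than $k$ form $W'=N'\times D_1$. The manifold $N'$ is obtained from a collar of its boundary by attaching handles of index at least $n-4\ge4$. Hence the pair $(\partial W',\partial N'\times D_1)$ is $2$-connected, and the attaching spheres of the $k$-handles can be homotoped into $\partial N'\times\{0\}$. They have dimension at most two, while $\dim\partial N'\ge5$ and $\dim\partial W'\ge7$. By general position their images can be taken embedded and disjoint, and the homotopy can be taken to be an isotopy of their union.

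In the normal framing of such a sphere, the two coordinate directions of $D_1$ define a map from $S^{k-1}$ to the Stiefel manifold $V_2(\R^{n-k})$. This manifold is $(n-k-3)$-connected, and $n-k-3\ge k-1$. So the framing is homotopic to one whose last two vectors are those directions. The handle is then the product of $D_1$ with a $k$-handle attached to $N'$. The homotopy classes of the attaching maps have not changed, so neither has the complex.
\end{proof}

We can now state the topological core of the proof.

\begin{prop}
\label{prp:model}
There are a Morse function $f$ on $M$, disjoint embeddings $N_\pm\times D_1\subset M$ with $N_\pm$ compact of dimension $n-2$, and Morse functions
\[
g_\pm\colon N_\pm\to[0,3],\qquad F_\pm\colon N_\pm\times\R^2\to\R
\]
with the following properties.
\begin{itemize}
\item[(a)] $\partial N_\pm=g_\pm^{-1}(3)$, and all critical values of $g_\pm$ are less than $1$.
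\item[(b)] $f=g_-+|y|^2$ on $N_-\times D_1$, and $f=\mathrm{const}-g_+-|y|^2$ on $N_+\times D_1$.
\item[(c)] $F_\pm=g_\pm-|y|^2$ outside a compact subset of $\{g_\pm<1\}\times\{|y|<1\}$.
\item[(d)] If $c_0$ is the number of critical points of $f$ outside $N_\pm\times D_1$, then
\[
\#\Crit(F_-)+c_0+\#\Crit(F_+)=\stab(M).
\]
\end{itemize}
If $(M,\omega)$ is symplectic, we can also arrange that $N_\pm\times\{0\}$ are symplectic and that $\omega=\omega|_{N_\pm}+dy_1\wedge dy_2$ on $N_\pm\times D_{r_0}$ for some $r_0>0$.
\end{prop}
\begin{proof}
\emph{Step 1: the middle handles.} Take $G,C,T,T'$ as in Lemma~\ref{lem:alg}, and realise $T$ by births. The handles of indices $3,\dots,n-3$ form a cobordism with fundamental group $\pi_1(M)$, to which (H1) and (H2) apply. Perform the changes of basis in these degrees, and cancel the summands $E_k(\Lambda)$ of $T'$ with $3\le k\le n-4$.

Let $G'$ be the new handle complex of $M$. It has the same rank as $C$ in each degree $4,\dots,n-4$; let $c_0$ be the sum of these ranks. Elementary changes in degrees one and two turn its part $G'_{[1,3]}$ in degrees $1,2,3$ into the direct sum of $C_{[1,3]}$ and copies of $E_1(\Lambda)$ and $E_2(\Lambda)$. The dual statement holds at the upper end. Let $W_-$ be the union of the handles of index at most three, and $W_+$ the union of those of index at least $n-3$. These are disjoint. We treat $W=W_-$; the same argument for the dual decomposition treats $W_+$.

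\emph{Step 2: the low handles.} Lemma~\ref{lem:compress} writes $W$ as the product of $D_1$ with an $(n-2)$-dimensional handlebody. Attach an infinite collar to the latter and call the result $\widehat N$. Let $g\colon\widehat N\to[0,\infty)$ be a proper self-indexing Morse function inducing the handle decomposition. Choose a corresponding gradient-like field $v$ with $dg(v)=2g$ on $\{g\ge4\}$. On $\widehat N\times\R^2$ consider $F_0=g-|y|^2$, the gradient-like field $(v,-y)$, and
\[
S=\{\tfrac12\le F_0\le\tfrac72,\ \ g|y|^2\le100\}.
\]
On $S$ we have $|y|^2\le10$ and $g\le14$. Where $g|y|^2=100$ on $S$ we have $g\ge10$, so $g|y|^2$ is constant along trajectories there. Thus $S$ is a compact cobordism with product side boundary.

The lower end of $S$ is obtained from $\{\frac12\le g\le R\}\times S^1$, for some $R\ge10$, by collapsing the circles over the sphere $\{g=\frac12\}$. It is connected, and by van Kampen's theorem its fundamental group is $\pi_1(\widehat N)=\pi_1(M)$. The critical points of $F_0$ in $S$ are those of $g$ of index $1,2,3$. They now have index $3,4,5$, and $5\le n-3$. The trajectories between them lie in $\{y=0\}$, so the handle complex of $S$ is $G'_{[1,3]}$ shifted by two.

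By (H1) and (H2) we can perform the remaining changes of basis and cancellations in $S$. This changes $F_0$, inside $S$, to a Morse function $F$. The only critical point outside $S$ comes from the minimum of $g$, and $C_0=\Lambda$. Hence $\#\Crit(F)$ is the rank of $C$ in degrees $0,\dots,3$.

\emph{Step 3: normalisation.} Replace $g$ by $g/16$ and $F(x,y)$ by $F(x,4y)/16$, and put $N_-=\{g\le3\}$, $g_-=g$, $F_-=F$. Then (a) and (c) hold. Identify $W_-$ with $\{g+|y|^2\le5\}\subset\widehat N\times\R^2$, which contains $N_-\times D_1$, and put $f=g+|y|^2$ there. Define $f$ on $W_+$ in the dual way, with a large additive constant. Extend it over the middle handles with one critical point for each. This gives (b) and (d).

\emph{Step 4: the symplectic case.} Consider the open manifold $V=\{g<4\}\times\{0\}$ in the interior of $W$. Choose a compatible almost complex structure $J$, and an orthonormal normal frame $(v_1,v_2)$ along $V$ for the associated metric. Both $v_2$ and $Jv_1$ are sections of the unit sphere bundle of $v_1^\perp$, which has fibre $S^{n-2}$. They are homotopic, since $V$ has the homotopy type of a $3$-complex. Thus $TV=\langle v_1,v_2\rangle^\perp$ is homotopic to the symplectic subbundle $\langle v_1,Jv_1\rangle^\perp$.

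By Theorem~\ref{thm:gromov} and isotopy extension, a diffeomorphism supported in the interior of $W$ makes a neighbourhood of $N_-$ in $V$ symplectic. We transport $f$ and the coordinates by this diffeomorphism. The normal bundle is a trivial plane bundle, so it is also trivial as a symplectic bundle. The symplectic neighbourhood theorem gives a second tubular neighbourhood, with the product symplectic form. By uniqueness of tubular neighbourhoods, after a further isotopy the two parametrisations differ near $N_-$ by a map $N_-\to O(2)$. Such a map preserves $g+|y|^2$, so we may absorb it in the coordinates. Do the same in $W_+$.
\end{proof}

From now on, fix a smooth nonincreasing function $\chi\colon[0,3]\to[0,1]$ which equals $1$ on $[0,\frac32]$ and $0$ on $[2,3]$. We write $N,g,F$ for $N_-,g_-,F_-$.

\subsection{Rotating the normal planes: proof of Theorem~\ref{thm:lag}}
Apply Proposition~\ref{prp:model} to $M=L$. We work in $T^*L$ and begin with the graph $L_1$ of $\eps\,df$, a Hamiltonian image of the zero section. Over $N\times D_1$ use coordinates $(x,\xi)\in T^*N$ and $z=y+i\eta\in\mathbb C^2$, where $\eta$ is dual to $y$. Define $\alpha,\beta\in(0,\frac\pi2)$ by $\tan\alpha=2\eps$ and $\tan\beta=32\eps$. In these coordinates
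\[
L_1=\{\xi=\eps\,dg,\ z\in e^{i\alpha}\R^2\}.
\]
Choose a smooth function $\kappa\ge0$ on $[0,\infty)$ which vanishes on $[\frac34,\infty)$ and satisfies $0\le-2\kappa'\le\pi-\alpha-\beta$, with $-2\kappa'=\pi-\alpha-\beta$ on $[0,\frac14]$. The Hamiltonian $\chi(g(x))\,\kappa(|z|^2)$ extends by zero to $T^*L$. With the convention $\dot q=\partial_pH$, $\dot p=-\partial_qH$, its time-one map is
\[
(x,\xi,z)\mapsto\bigl(x,\ \xi-\kappa(|z|^2)\chi'(g)\,dg,\ e^{i\theta}z\bigr),\qquad\theta=-2\chi(g)\kappa'(|z|^2).
\]
Let $L_2$ be the image of $L_1$.

No intersection with the zero section has been created. Indeed, $0<\alpha+\theta\le\pi-\beta$, so a point of $L_2$ over $N\times D_1$ with $\eta=0$ has $z=0$. At such a point $\xi=(\eps-\kappa(0)\chi'(g))\,dg$, and the coefficient is positive. Hence $\xi=0$ only at the critical points of $g$. All these intersections lie in $U=\{g\le1,\ |z|\le\frac12\}$.

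The rotation preserves $U$, and $\alpha+\theta=\pi-\beta$ on $U$. Therefore $L_2\cap U$ is the part in $U$ of the graph of $\eps\,d(g-16|y|^2)$. By (c), the function $F(x,4y)$ agrees with $g-16|y|^2$ outside a compact subset of $\{g<1,\ |y|<\frac14\}$. Interpolate linearly between these two functions. For small $\eps$, the moving parts of the graphs of $\eps$ times their differentials stay in $\{g<1,\ |z|<\frac13\}$. This isotopy of $L_2$ is generated by a function of $(x,y)$, which we may cut off between $|z|=\frac13$ and $|z|=\frac12$. So it is a Hamiltonian isotopy supported in $U$. Afterwards, the intersections over $N\times D_1$ correspond to the critical points of $F$, and they are transverse.

Do the same over $N_+\times D_1$, conjugating by the fibrewise map $p\mapsto-p$. By (d), the resulting Hamiltonian image of the zero section meets it transversely in $\stab(L)$ points. Conjugate the whole isotopy by a fibrewise contraction, so that the trace of $L$ lies in a prescribed Weinstein neighbourhood, and cut off the Hamiltonian away from this trace. This proves the first statement. The second follows from it and the lower bounds of \cite{DRG} and \cite{LS}.\qed

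\subsection{Proof of Theorem~\ref{thm:ham}}
\label{sec:hamproof}
Apply the symplectic version of Proposition~\ref{prp:model} to $M=X$. We first choose a small $r<r_0/2$, and then a small $\eps>0$ depending on $r$. In particular, we require
\[
a:=\pi-\eps-\eps/r^2>0.
\]
Choose a smooth function $h\le0$ on $[0,\infty)$ which vanishes on $[3r^2,\infty)$ and satisfies $0\le h'\le a$, with $h'=a$ near $[0,r^2]$. Then $|h|\le3\pi r^2$. On the tube $N\times D_{2r}$, replace $\eps f$ by
\[
H=\eps g+\eps|y|^2+\chi(g)\,h(|y|^2).
\]
This agrees with $\eps f$ near the boundary of the tube. On a neighbourhood of $U=\{g\le1\}\times D_r$ we have
\[
H=\pi|y|^2+\eps\,(g-|y|^2/r^2)+h(0).
\]
The flow $R_t$ of $\pi|y|^2$ rotates the $y$-plane, and $R_1=\id$. Put $F^r(x,y)=F(x,y/r)$ and define
\[
H_t=\pi|y|^2+\eps F^r\circ R_t^{-1}+h(0)\ \text{ on }U,\qquad H_t=H\ \text{ on the rest of the tube}.
\]
By (c), the two formulas agree near $\partial U$, so $H_t$ is smooth and $1$-periodic in $t$. On $N_+\times D_{2r}$, make the same construction for $-f$ and $-\omega$, and take the negative of the resulting Hamiltonian. Outside the two tubes put $H_t=\eps f$. Let $\phi^t$ be the flow of $H_t$.

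The functions $g$ and $|y|^2$ Poisson commute. They are therefore conserved on the tube outside $U$ and near $\partial U$, so the tube and $U$ are invariant. We count fixed points in three regions; the second tube behaves like the first.

\emph{Outside the tubes,} $\phi^1=\phi^\eps_f$. For small $\eps$ there are exactly $c_0$ fixed points, all nondegenerate.

\emph{In the tube but outside $U$,} the coordinate $y$ rotates along each orbit with the constant angular speed
\[
2\bigl(\eps+\chi(g)h'(|y|^2)\bigr)\in(0,2\pi).
\]
A fixed point must thus have $y=0$, and hence $g>1$. Its coordinate $x$ follows the Hamiltonian vector field $X_g$ multiplied by the constant $\eps+h(0)\chi'(g)$. This constant is positive and at most $\eps+3\pi r^2\max|\chi'|$. The field $X_g$ has no zeros on the compact set $\{1\le g\le3\}$, so the periods of its closed orbits there have a positive lower bound, independent of $r$ and $\eps$. For small $r$ and $\eps$ there is no fixed point in this region.

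\emph{In $U$,} the flow is $\phi^t=R_t\circ\phi^{\eps t}_{F^r}$, so $\phi^1=\phi^\eps_{F^r}$. With $r$ fixed and $\eps$ small, the fixed points are the critical points of $F^r$, and they are nondegenerate. Their orbits lie in discs $\{x\}\times D_r$, and so are contractible.

By (d), $\phi^1$ has exactly $\stab(X)$ fixed points. In the tubes, $y$ stays in $D_{2r}$ and $x$ moves with speed $O(\eps+r^2)$. Elsewhere the speed is $O(\eps)$. So the isotopy is as $C^0$-small as we wish. This proves the first statement, and the second follows from the lower bound of \cite{DRG}.\qed

\medskip
The claim in Remark~\ref{rem} follows as well. The graphs of a sufficiently $C^0$-small Hamiltonian isotopy stay in a Weinstein neighbourhood of the diagonal. After a cut-off they form a Hamiltonian isotopy of the zero section of $T^*X$, to which the bound of \cite{LS} applies.

\subsection{Proof of Corollary~\ref{cor}}
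For (1), take $X$ from Proposition~\ref{prp:kahler} with $2j=n$. Proposition~\ref{prp:gap} gives
\[
\Morse(X)-\stab(X)\ge2(\log_{120}m-2n-8),
\]
which exceeds $D$ for large $m$. Now apply Theorem~\ref{thm:ham}.

For (2), take $L$ from Proposition~\ref{prp:ten} with $\log_{120}m>D$. Every Morse function on $L$ has at least $d(A_m)>D$ critical points of index one. Theorem~\ref{thm:lag} provides a Hamiltonian image of the zero section with $\stab(L)\le10$ transverse intersections.\qed

\end{document}
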